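\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\sO}{\mathcal O}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\title{Shokurov's theorem for Fano fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano manifold, anticanonical divisor, base locus, Calabi--Yau threefold}

\begin{document}

\begin{abstract}
We prove that the general anticanonical divisor of a smooth Fano fourfold is smooth whenever the anticanonical base locus contains no surface. Among the fourfolds with $h^0(-K_X)\geq 4$, those without a smooth anticanonical divisor are precisely the ones in the 22 families of H\"oring and Secci and the products of two del Pezzo surfaces of degree one. The method also yields smooth ladders on Fano manifolds of coindex four and a Bertini theorem on simply connected Calabi--Yau threefolds.
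\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}
The classification of Fano threefolds rests on the following theorem, which brings K3 surfaces into the subject.

\begin{theorem}[\cite{Sho80}]
The general anticanonical divisor of a smooth Fano threefold is smooth.
\end{theorem}

Mella \cite{Mel99} extended it to fundamental divisors on Fano manifolds of coindex three. On a smooth Fano fourfold, the general anticanonical divisor $Y$ has canonical singularities by Kawamata \cite{Kaw00}. They are isolated by H\"oring and Voisin \cite{HV11} and terminal by Heuberger \cite{Heu15}. Smoothness can fail, as it does for a product of two del Pezzo surfaces of degree one \cite[Ex.2.12]{HV11}.

H\"oring and Secci found a systematic source of singularities: if $h^0(X,-K_X)\geq 3$ and the base locus is an irreducible normal surface, then $Y$ is singular \cite[Thm.1.3]{HS25a}. They also classified the fourfolds with $h^0(X,-K_X)\geq 4$ whose base scheme is a smooth irreducible surface, and obtained 22 families \cite[Thm.1.2, Cor.1.3]{HS25b}. These results leave open whether base points and base curves can force singularities too. We show that they never do.

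\begin{theorem}\label{thm:main}
Let $X$ be a smooth Fano fourfold such that $\Bs|-K_X|$ has dimension at most one. Then the general anticanonical divisor is a smooth Calabi--Yau threefold.
\end{theorem}

Nothing is assumed about the scheme structure of the base locus, the degree or the Picard number. The theorem is the case $n=4$ of a statement valid in every dimension.

\begin{theorem}\label{thm:ladder}
Let $X$ be a simply connected projective manifold of dimension $n\geq 3$, and let $L$ be an ample divisor with $-K_X\simeq (n-3)L$. Assume that $\dim\Bs|L|\leq 1$, and let $D_1,\dots,D_{n-2}\in|L|$ be general. Then:
\begin{enumerate}[i.]
\item $D_1\cap\dots\cap D_k$ is smooth for every $k\leq n-3$;
\item $D_1\cap\dots\cap D_{n-2}$ is an irreducible surface with at most Du Val singularities;
\item $|2L|$ is basepoint-free.
\end{enumerate}
\end{theorem}

For $n=3$ this says that on a simply connected Calabi--Yau threefold, the general member of a complete ample linear system without fixed components has Du Val singularities.

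The same tools apply to surfaces in the base locus. They show that, up to one product family, the list of H\"oring and Secci accounts for every failure of Shokurov's theorem with at least four sections.

\begin{theorem}\label{thm:list}
Let $X$ be a smooth Fano fourfold with $h^0(X,-K_X)\geq4$. Then $X$ has no smooth anticanonical divisor if and only if it is one of the fourfolds forming the 22 families of \cite[Cor.1.3]{HS25b}, or a product of two del Pezzo surfaces of degree one. In all cases $|-2K_X|$ is basepoint-free.
\end{theorem}

\begin{theorem}\label{thm:prime}
Let $X$ be a Fano manifold of dimension $n\geq4$ and Picard number one with $-K_X\simeq(n-3)L$. If $h^0(X,L)\geq n$, then $\dim \Bs|L|\leq1$, so Theorem \ref{thm:ladder} applies. In particular, every smooth Fano fourfold with $\rho(X)=1$ and $h^0(X,-K_X)\geq4$ has a smooth anticanonical divisor.
\end{theorem}

For comparison, freeness of $|mL|$ was known for $m\geq4$ \cite{Liu18}, and the question whether the general member of $|-2K_X|$ on a fourfold is terminal was left open in \cite{Par22}.

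We do not treat fourfolds which have both $h^0(X,-K_X)\leq3$ and a surface in the base locus. Secci \cite{Sec26} recently constructed an example with three sections. No smooth Fano fourfold with two sections seems to be known.

\subsection{General strategy and structure of the proof}
Let $S\subset Y$ be the general surface and threefold sections. The method of minimal lc centres \cite{Amb99,Kaw00,Flo13,Heu15} shows that $(Y,S)$ is log canonical, so $S$ is a stable surface. We have to rule out its double curves, cusps and simple elliptic points. This is the borderline case in which that method gives no contradiction.

Our main tool is the integral homology of $S$. By the Lefschetz theorem $H_1(S,\Z)=0$, and by Bertini's theorem every canonical form vanishes on the singular locus. Together these facts compute the Albanese variety of a resolution $\tilde S$ up to isomorphism, and not merely up to isogeny, in terms of the curves over the singular locus (Proposition \ref{prop:top}). The Mayer--Vietoris sequence used here is a familiar tool for stable surfaces, see \cite{FPR15}.

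Now let $S$ move. Its Albanese variety has no constant part, whereas base curves are constant. It follows that if $\tilde S$ is irregular, it is fibred over a curve and its canonical divisor is a multiple of a section, up to vertical curves. Adjunction on a fibre then gives a parity obstruction. One case survives, and it is excluded by a local computation for curves of genus two. Rational double curves are excluded by counting degenerate cusps.

Section \ref{sec:large} deals with base surfaces. There we reduce to the situation of \cite{HS25b}, whose classification and whose results on elliptic fibrations we use.

\section{Notation and basic results}

We work over $\C$ and follow \cite{Kol13} for singularities of pairs and \cite{BHPV04} for surfaces. Linear equivalence is written $\simeq$, and $W^\nu$ is the normalisation of $W$. Homology has integral coefficients unless stated otherwise. We often omit pull-backs of $L$ from the notation.

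\subsection{Some surface singularities}

\begin{fact}[{\cite[Sect.4]{KSB88}, \cite[Sect.3.3]{Kol13}}]\label{fact:slc}
A singular point of a Gorenstein semi-log canonical surface $S$ is a Du Val point, a simple elliptic point, a cusp, a double normal crossing point, a pinch point or a degenerate cusp. Let $D\subset S^\nu$ be the conductor.
\begin{enumerate}[i.]
\item For an irreducible double curve $\Gamma\subset S$, its preimage $\tilde\Gamma\subset D^\nu$ is a double cover of $\Gamma^\nu$. We call $\Gamma$ \emph{split} if $\tilde\Gamma$ is disconnected.
\item Away from the degenerate cusps, $D$ and the double locus are smooth. A degenerate cusp at which the double locus has $b$ branches has $b$ preimages in $S^\nu$, all of them nodes of $D$. One can index the branches by $\Z/b$ so that the $j$-th node joins the branches $j$ and $j+1$.
\item The nodes of $D$ are smooth or cyclic quotient points of $S^\nu$. On a log resolution of $(S^\nu,D)$, the curves of log discrepancy zero over a node form a possibly empty chain of rational curves joining its two branches.
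\item The pull-back of $K_S$ to $D^\nu$ is $K_{D^\nu}+P$, where $P$ is the reduced preimage of the nodes.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{Sai74}]\label{fact:elliptic}
Let $(S,p)$ be a simple elliptic complete intersection singularity with exceptional curve $C$, and set $e=-C^2$. Then $e\leq4$, and $(S,p)$ is the cone over $(C,\sO_C(-C))$. For $e=1,2,3$ it is a hypersurface of degree $w=6,4,3$ for the weights $(1,2,3)$, $(1,1,2)$, $(1,1,1)$ respectively. For $e=4$ it is the intersection of two quadrics in $\C^4$, and we set $w=2$.
\end{fact}

\subsection{Fibrations of genus two}

\begin{lemma}\label{lem:genus2}
Let $f\colon\Sigma\to\Lambda$ be a relatively minimal fibration of genus two from a smooth surface onto a curve. Let $C$ be a section meeting the general fibre in a Weierstra\ss\ point. Then the evaluation map $f_*\omega_\Sigma\to\omega_\Sigma|_C$ is surjective.
\end{lemma}

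\begin{proof}
We work over a small disc with coordinate $t$. Over the punctured disc the family has an equation
$$y^2=P(x,t)=\prod_{i=1}^5\bigl(x-r_i(t)\bigr),\qquad \sum r_i=0,$$
where $C$ is the section at infinity and the $r_i$ are distinct Puiseux series. After a substitution $(x,y)\mapsto(t^{2k}x,t^{5k}y)$, the number $s:=\min\ord r_i$ satisfies $0\leq s<2$.

A \emph{cluster} is a set of roots of the form $\{r_j:\ord(r_j-r_i)\geq\rho\}$. Two clusters with at least three elements meet, so they are nested. The smallest such cluster is Galois invariant, hence the mean $c(t)$ of its elements is holomorphic. Given any three roots, the smallest cluster containing them contains this one. So their distances to $c$ are bounded by a constant times the diameter of the triple.

For $x\in\C$ let $d_1\leq\dots\leq d_5$ be its distances to the roots. By the preceding remark $|x-c|\lesssim d_3$, with a constant independent of $x$ and $t$. Since the roots have mean zero, $d_5\gtrsim|x|+|t|^s$. Rescaling $x$ by $|t|^s$, we find for the area measure $dA$ that
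$$\int_\C\frac{|x-c|^2}{|P|}\,dA\lesssim\sum_{i<j}\int_\C\frac{dA}{|x-r_i|\,|x-r_j|\,(|x|+|t|^s)}\lesssim|t|^{-s}\log\frac1{|t|}.$$
As $s<2$, the right hand side is integrable over the disc. Thus $\eta=(x-c)\,dx\wedge dt/y$ is square integrable, and so it is holomorphic on $\Sigma$.

The model $\{y^2=P\}$, compactified fibrewise in $\PP(1,2,5)$, is smooth along the section at infinity with coordinates $(x^2/y,t)$. The form $\eta$ does not vanish there. The minimal resolution of this model maps onto $\Sigma$ by relative minimality, so $\eta$ has no zero on $C$.
\end{proof}

\section{The general surface section}

\begin{setup}\label{setup}
Let $X$ be a simply connected projective manifold of dimension $n\geq3$. Let $L$ be ample with $-K_X\simeq(n-3)L$ and $h^0(X,L)\geq n-1$. Choose general subspaces
$$V'\subset V\subset H^0(X,L)$$
of dimensions $n-3$ and $n-2$, and let $Y\supset S$ be their zero schemes.

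Then $Y$ is a normal threefold with canonical singularities and $K_Y\simeq0$. This is \cite[Thm.1.1]{Flo13}, applied along the ladder. (If $n\geq4$ and $L$ is a proper multiple in $\Pic X$, then $|L|$ is basepoint-free \cite[Rem.4.5]{Liu19}.) The pair $(Y,S)$ is lc by \cite[Prop.4.2]{Kaw00}. So $S$ is a semi-log canonical local complete intersection with $K_S\simeq L|_S$.

By Kodaira vanishing, $H^1(\sO_Y)=H^2(\sO_Y)=0$ and all sections of $L|_Y$ and $L|_S$ extend to $X$. By Bertini's theorem, the complement of each rung of the ladder in the preceding rung is smooth and affine. The Lefschetz theorem therefore shows that $S$ is connected and $H_1(S)=0$.

If $S$ has embedding dimension at most three at $p$, the differential $V\to\Omega_X\otimes L|_p$ has a kernel of dimension at most one. A general hyperplane $V'$ meets this kernel trivially. Hence:
\begin{enumerate}
\item[(G)] \emph{$Y$ is smooth at any finite set of points of $S$ which have embedding dimension at most three and do not depend on $V'$.}
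\end{enumerate}
In particular $Y$ has isolated singularities. At a simple elliptic point with $e=4$, the space $V'$ contains a general element of the two-dimensional kernel, so $Y$ has an ordinary double point.

Let $\mu\colon Y'\to Y$ be a log resolution of $Y$ and the base ideal. Write $\mu^*|L|_Y|=|M'|+\Phi$ with $|M'|$ basepoint-free. We may assume that $M'=\varphi^*H$, where $\varphi\colon Y'\to U$ is a fibration onto a smooth variety and $H$ is big and basepoint-free. Set $\Delta=\Phi-K_{Y'/Y}$, so that
\begin{equation}\label{eq:adj}
K_{Y'}+\Delta+M'\simeq\mu^*L.
\end{equation}
The coefficients of $\Delta$ are integers at most one. Let $N$ be the part with coefficient one. Then $N-\Delta$ is effective and $\mu$-exceptional.

Let $S'\in|M'|$ be the smooth surface corresponding to $S$. Let $F'$ be a connected component of $S'$, and put $F=\mu(F')$. If $\dim U\geq2$, then $F'=S'$. Otherwise $U=\PP^1$ and $F'$ is a general fibre of $\varphi$.

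Finally, let $\pi\colon\tilde S\to S$ be the minimal resolution of $S^\nu$. Let $Z$ be the singular locus of $S$ and $\tilde Z=\pi^{-1}(Z)$, both reduced. Note that $Z\subset\Bs|L|$.
\end{setup}

The first lemma is a variant of the argument for \cite[Prop.4.2]{Kaw00}.

\begin{lemma}\label{lem:lc}
Let $v$ be a divisorial valuation of log discrepancy zero for $(Y,S)$. Let $D\sim_\Q L|_Y$ be effective and contain no mobile component of $S$. Then $v(D)\leq v(S)$.

Consequently, every stratum of $N$ dominates $U$. In particular $N$ has no triple points, it is smooth if $\dim U=2$, and it is empty if $\dim U=3$.
\end{lemma}

\begin{proof}
Suppose that $v(D)>v(S)$, and set $\Theta=(1-\varepsilon)S+\varepsilon D$ with $0<\varepsilon\ll1$. Outside $\Bs|L|$ both $Y$ and $S$ are smooth, so $(Y,\Theta)$ is klt there. The lc threshold $c$ of $\Theta$ is less than one. Hence a minimal lc centre $W$ of $(Y,c\Theta)$ lies in $\Bs|L|$, and $L-(K_Y+c\Theta)$ is ample.

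The restriction $H^0(Y,L)\to H^0(W,L)$ is surjective by \cite[Thm.2.2]{Fuj11a}. By subadjunction \cite[Thm.1.2]{FG12} there is a klt pair $(W,\Delta_W)$ with $L|_W-K_W-\Delta_W$ ample. As $\dim W\leq2$, effective non-vanishing \cite[Thm.3.1]{Kaw00} gives $H^0(W,L)\neq0$, a contradiction.

If a stratum of $N$ does not dominate $U$, it lies in some $D'\in|mM'|$. Apply the first statement to $D=\mu_*(\Phi+D'/m)$, to the order of vanishing along the stratum, and to a general $S$.
\end{proof}

\begin{lemma}\label{lem:mon}
\begin{enumerate}[i.]
\item Fix $Y$ and let $F$ vary. The monodromy representation on $H_1(F',\Q)$ is semisimple and has no non-zero invariants.
\item Let $\Gamma\subset F$ be a curve which does not depend on $F$, and let $\tilde\Gamma$ be the normalisation of its preimage curve in $F^\nu$. Then the transfer $\tau\colon H_1(\Gamma^\nu)\to H_1(\tilde\Gamma)$ becomes zero in $H_1(F',\Q)$.
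\item If $\dim U=2$ and $\Lambda=\varphi(S')$, then $\Alb(S')\to J(\Lambda)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The total space of the family of surfaces $F'$ is $Y'$ or a projective bundle over $Y'$, so it has $b_1=0$. Item i.\ follows from the invariant cycle theorem and the semisimplicity theorem \cite[4.1.1, 4.2.6]{Del71}. The classes in ii.\ are invariant, hence zero.

For iii., note that $h^i(\sO_{Y'})=h^i(\sO_U)=0$ for $i=1,2$. By \cite{Kol86} we have $R^1\varphi_*\omega_{Y'}\simeq\omega_U$ and $H^1(U,\varphi_*\omega_{Y'}\otimes H)=0$. Therefore
$$q(S')=h^2(Y',-M')=h^1(Y',K_{Y'}+M')=h^0(U,K_U+H)=g(\Lambda).$$
Since $S'\to\Lambda$ has connected fibres, it is surjective on $H_1$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:top}
We have $H^0(\tilde S,K_{\tilde S})=H^0(S,K_S)$, and the natural map
$$H_1(\tilde Z)\to H_1(\tilde S)\oplus H_1(Z)$$
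is an isomorphism. It restricts to an isomorphism of lattices
\begin{equation}\label{eq:iota}
\iota\colon H_1(\tilde Z^\nu)\longrightarrow H_1(\tilde S)\oplus H_1(Z^\nu).
\end{equation}
\end{proposition}

\begin{proof}
The divisor $\pi^*K_S-K_{\tilde S}$ is reduced and supported in $\tilde Z$. Every section of $K_S$ extends to $X$, so it vanishes on $Z$. This proves the first statement. By Serre duality, $\pi^*\colon H^2(\sO_S)\to H^2(\sO_{\tilde S})$ is an isomorphism.

Consider the Mayer--Vietoris sequence of mixed Hodge structures
$$H^1(\tilde S,\Q)\oplus H^1(Z,\Q)\to H^1(\tilde Z,\Q)\xrightarrow{\ \delta\ }H^2(S,\Q).$$
The image $I$ of $\delta$ is killed by $\pi^*$, and its Hodge types are among $(0,0),(0,1),(1,0)$. The surface $S$ is Du Bois \cite[Cor.6.32]{Kol13}, so $\mathrm{Gr}^0_FH^2(S,\C)=H^2(\sO_S)$. Hence $\mathrm{Gr}_F^0I_\C=0$, and $I=0$ by Hodge symmetry.

Dually, the map in the statement is injective over $\Q$. It is injective because $H_1$ of a projective curve is torsion-free. It is surjective by the integral Mayer--Vietoris sequence, since $H_1(S)=0$. Taking the integral classes of weight $-1$ gives \eqref{eq:iota}.
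\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ladder}]
Since $L$ is ample and $\dim\Bs|L|\leq1$, we have $h^0(X,L)\geq n-1$. We use the notation of Setup \ref{setup}. Every curve in $Z$ is a component of $\Bs|L|$, so it does not move with $S$.

\smallskip
{\em Step 1. The surface $S$ is irreducible.}
Otherwise $U=\PP^1$ and $L|_Y\simeq kF$, with $k\geq2$ and $h^0(Y,L)=k+1$. The threefold $Y$ has isolated complete intersection singularities, so its punctured local schemes have no non-trivial \'etale covers \cite[X.3.4]{SGA2}. Thus the $\Q$-Cartier divisor $F$ is Cartier. Riemann--Roch and Kodaira vanishing give the contradiction
$$h^0(Y,kF)=k\,h^0(Y,F)+\tfrac16(k^3-k)F^3>2k.$$

\smallskip
{\em Step 2. Every curve $\Gamma\subset Z$ is rational.}
For $\gamma\in H_1(\Gamma^\nu)$, Lemma \ref{lem:mon} gives $\iota(\tau\gamma)=(0,2\gamma)$. So $\tau\gamma$ is divisible by two in $H_1(\tilde\Gamma)$. This means that $J(\Gamma^\nu)\to J(\tilde\Gamma)$ kills all the $2$-torsion points. For a double cover this map has a kernel of order at most two, so $g(\Gamma^\nu)=0$.

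Let $C_1,\dots,C_r$ be the normalisations of the irrational components of $\tilde Z$. Now \eqref{eq:iota} reads
\begin{equation}\label{eq:alb}
J(C_1)\times\dots\times J(C_r)\xrightarrow{\ \sim\ }\Alb(\tilde S).
\end{equation}
Each $C_i$ is a connected double cover of a curve in $Z$, or lies over a simple elliptic point.

\smallskip
{\em Step 3. Let $C$ be one of the $C_i$, and let $m$ be the order along $C$ of a general section of $K_S$, pulled back to a section of $\pi^*K_S$. Then $m=2$ if $C$ lies over a curve, and $m=w$ if $C$ lies over a simple elliptic point.}

Suppose that $C$ lies over a curve $\Gamma$. The threefold $Y$ is smooth at the generic point of $\Gamma$, and all members of $|L|_Y|$ are singular along $\Gamma$. So $m\geq2$. If $m\geq3$, the quadratic term along $\Gamma$ of every member vanishes on both branches of $S$. The curve of tangent directions in $\PP(\mathcal N^*_{\Gamma/Y})$, which is birational to $C$, is then independent of $S$. So the image of $H_1(C)$ in $H_1(\tilde S)$ is monodromy invariant. This contradicts \eqref{eq:alb} and Lemma \ref{lem:mon}.

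Suppose that $C$ lies over a simple elliptic point $p$. If $e\leq3$, then $Y$ is smooth at $p$, and we take the weighted blow-up given by Fact \ref{fact:elliptic}. If $e=4$, we blow up the ordinary double point $p\in Y$. Let $G$ be the exceptional divisor and $v=\ord_G$. Both $v(S)$ and the log discrepancy of $v$ over $Y$ equal $w$. The filtration that $v$ induces on $\sO_{S,p}$ is the filtration by the order along $C$.

The curve $C$ appears on $S'$ as a component of $N_1\cap S'$ for some component $N_1$ of $N$, and $m=\ord_{N_1}(S)$. The only lc centres of $(Y,S)$ near $p$ are $S$ and $p$, so $\mu(N_1)=p$. The centre of $N_1$ on the blow-up is therefore $G$ or $C$. As $G$ is Cartier at the generic points of both, we get $m\geq w$.

Assume that $m>w$. Let $s\in H^0(Y,L)$ define $S$, and let $s_1$ be a section not proportional to $s$. Near $p$ we can write $s_1=us+s_2$ with $v(s_2)>w$. Then $v(s_1-u(p)s)>w$, which contradicts Lemma \ref{lem:lc}.

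\smallskip
{\em Step 4. If $r>0$, then $r=1$ and $C=C_1$ lies over a simple elliptic point with $e=3$. Moreover, the Albanese map is a fibration of genus two, and $C$ is a section through Weierstra\ss\ points.}

A general canonical divisor of $\tilde S$ has the form
\begin{equation}\label{eq:can}
\textstyle\sum_i(m_i-1)C_i+(\text{mobile part})+K_0,
\end{equation}
where $K_0$ consists of rational curves and strict transforms of base curves not contained in $Z$. The Albanese map contracts $K_0$ by Lemma \ref{lem:mon}. Since $N\neq0$, we have $\dim U\leq2$.

If $\dim U=2$, the Albanese map is the fibration onto $\Lambda$, by Lemma \ref{lem:mon}. It contracts the mobile part. By \eqref{eq:alb} every $C_i$ dominates $\Lambda$ and $\sum g(C_i)=g(\Lambda)$. So $r=1$, and $C_1\to\Lambda$ is an isomorphism because it is one on $H_1$.

If $\dim U=1$, then $p_g(\tilde S)=1$ by Step 1, and there is no mobile part. From $\chi(\sO_{\tilde S})\geq0$ we get $q(\tilde S)\leq2$. If $q(\tilde S)=2$, the minimal model is abelian or properly elliptic. The $C_i$ lie in the canonical divisor by Step 3. In the first case they would be rational. In the second case they would lie in fibres of the elliptic fibration, and so generate an abelian subvariety of dimension at most one. Both contradict \eqref{eq:alb}. So $q(\tilde S)=1$, $r=1$, and $C_1$ maps isomorphically onto $\Lambda:=\Alb(\tilde S)$.

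In both cases we have a fibration $f\colon\tilde S\to\Lambda$ with section $C$. If $g$ is the genus of a fibre, then \eqref{eq:can} gives
$$2g-2=m-1.$$
So $m$ is odd, and Step 3 leaves only $m=e=3$. Then $g=2$, and $2C$ restricts to a canonical divisor of the general fibre.

\smallskip
{\em Step 5. The surface $S$ is normal and has no cusps.}
By Proposition \ref{prop:top}, the map
\begin{equation}\label{eq:graphs}
H_1(\tilde Z)/H_1(\tilde Z^\nu)\to H_1(Z)/H_1(Z^\nu)
\end{equation}
is an isomorphism. The cycle of curves over a cusp would give an element of its kernel, so there are no cusps.

Assume that $Z$ contains a curve. Let $\sigma$ and $\sigma'$ be the numbers of split and non-split curves in $Z$. Let $c$ be the number of degenerate cusps, and $b$ the total number of branches of $Z$ at them. The Mayer--Vietoris sequence gives $b_0(\tilde Z)=b_0(Z)$. Together with \eqref{eq:graphs}, this shows that the incidence graphs of $\tilde Z$ and $Z$ have the same Euler characteristic. An isolated point of $Z$ contributes one to each. By Fact \ref{fact:slc} we are left with
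$$2\sigma+\sigma'-b=\sigma+\sigma'+c-b,\qquad\text{that is,}\qquad c=\sigma.$$

For a curve $\Gamma\subset Z$, let $n_\Gamma$ be its number of branches at degenerate cusps. All components of $\tilde\Gamma$ are rational by Step 4. By Fact \ref{fact:slc}, the positive number $L\cdot\Gamma$ equals $n_\Gamma-2$ if $\Gamma$ is split, and $n_\Gamma-1$ otherwise. Hence $c>0$ and $b\geq3\sigma=3c$. So there is a degenerate cusp $p$ with at least three branches. The point $p$ and these branches do not depend on the general $S$.

Over a neighbourhood of $p$, the curve $N\cap S'$ is a disjoint union of chains, each joining two consecutive branches. Choose a node on one of them, and let $W$ be the double curve of $N$ through it. As $S'$ is general, $\mu(W)=p$. Since $N$ has no triple points, \eqref{eq:adj} and adjunction give
$$0=L\cdot W\leq2g(W)-2+M'\cdot W.$$
We have $M'\cdot W>0$ by Lemma \ref{lem:lc}. If $M'\cdot W=1$, then $W\simeq\PP^1$ because $|M'|$ is basepoint-free, and the inequality fails. So $W\cap S'$ has at least two points.

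The variety of pairs $(x,S')$ with $x\in W\cap S'$ is irreducible. Hence monodromy in $|M'|$ permutes these points transitively. On the other hand, monodromy fixes each branch of $Z$ at $p$. As there are at least three branches, each chain has two distinct ends and is determined by them. So monodromy preserves each chain with its orientation, and it fixes all the nodes. This is a contradiction. Thus $Z$ is finite and $S$ is normal.

\smallskip
{\em Step 6. Conclusion.}
Suppose that $r>0$, so that $\pi^*K_S=K_{\tilde S}+C$ with $C$ as in Step 4. A $(-1)$-curve is not contracted by $\pi$, so it has intersection number at least two with $C$. Yet it lies in a fibre of $f$. Hence there is no such curve, and Lemma \ref{lem:genus2} gives an exact sequence
$$0\to\mathcal H\to f_*\omega_{\tilde S}\to\omega_{\tilde S}|_C\to0$$
on the elliptic curve $\Lambda$. All canonical forms vanish on $C$, and $p_g(\tilde S)>0$. So the line bundle $\mathcal H$ is effective, and $H^0(\omega_{\tilde S}|_C)$ injects into $H^1(\mathcal H)$. The first space has dimension $-C^2=3$ and the second has dimension at most one, a contradiction.

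Thus $r=0$ and $S$ has only Du Val singularities. By (G) the threefold $Y$ is smooth. The higher rungs of the ladder are then smooth along $Y$, and they are smooth elsewhere by Bertini's theorem.

Finally, $S$ is the canonical model of a surface of general type with $p_g>0$. So $|2K_S|$ is basepoint-free \cite{Fra91,Rei88,CC91}. The restriction $H^0(X,2L)\to H^0(S,2K_S)$ is surjective and $\Bs|2L|\subset S$, so $|2L|$ is basepoint-free.
\end{proof}

\section{Surfaces in the base locus}\label{sec:large}

In this section we keep Setup \ref{setup}. We assume that $n\geq4$, that $h^0(X,L)\geq n$, and that $|L|_Y|$ has a fixed part $B\neq0$. Then $B$ is reduced and its strict transform lies in $N$. So $\dim U\leq2$ by Lemma \ref{lem:lc}.

\subsection{The case $\dim U=2$}

\begin{proposition}\label{prop:two}
Assume that $\dim U=2$. If $Y$ is smooth, it has an elliptic fibration. If $Y$ is singular, the base scheme of $|L|$ is a smooth irreducible surface.
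\end{proposition}

The conclusion of Step 1 below is a version of \cite[Thm.1.4]{HS25b} without a smoothness assumption on $B$.

\begin{proof}
{\em Step 1. The surface $B$ is irreducible, and $S=B\cup F$ has normal crossings along a smooth curve $C\simeq\Lambda$ of genus at least two. All its other singularities are Du Val.}

By Lemma \ref{lem:lc} the components $N_i$ of $N$ are disjoint and generically finite over $U$. So each $N_i\cap S'$ is a smooth connected curve which is nef and big on $N_i$ and dominates $\Lambda$. As $N+S'$ has no triple points, $S$ has no cusps and no degenerate cusps.

Let $B_1$ be a component of $B$, with strict transform $N_1$. The only curve of coefficient one in the different on $N_1$ is $N_1\cap S'$. Since $S$ is connected in codimension one, its image is a double curve $C\subset B_1\cap F$. Hence $S$ has normal crossings along $C$, and Du Val singularities at the other singular points on $B_1$. We have $2g(C)-2=L\cdot C>0$. All sections of $K_S$ vanish on $B$, so $p_g(N_1)=0$.

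The curve $\tilde Z$ contains two copies of $C$. Restricting $\iota$ to the classes $(\gamma,-\gamma)$ gives, up to a sign, an injection
$$j\colon H_1(C)\to H_1(N_1)\oplus H_1(S')=H_1(N_1)\oplus H_1(\Lambda)$$
with torsion-free cokernel. Both components of $j$ are surjective over $\Q$. Monodromy acts trivially on the first summand, and semisimply without invariants on the second. So $j$ is surjective over $\Q$, and hence it is an isomorphism.

The dual decomposition of $H^1(C,\Z)$ is orthogonal for the cup product, again by monodromy. A Jacobian is indecomposable as a principally polarised abelian variety, so one of the summands is zero. If $H_1(\Lambda)=0$, then $q(N_1)=g(C)\geq2$. So $N_1$ is birationally ruled, with $C$ as a section. Then $L|_{B_1}=K_{B_1}+C$ has degree $-1$ on the ruling, which is absurd. Hence $H_1(N_1)=0$ and $C\simeq\Lambda$.

In particular the classes $(\gamma,-\gamma)$ already map onto the summand $H_1(S')$. Since $\iota$ is injective, $B$ has no second component. For the same reason, if $\Gamma$ is a double curve of $F$, then $H_1(\tilde\Gamma)\to H_1(\Gamma^\nu)$ is injective. So $H_1(\tilde\Gamma,\Q)$ consists of transfers. The curve $\Gamma$ is a component of $\Bs|L|$, so these classes vanish in $H_1(\Lambda)$ by Lemma \ref{lem:mon}. But each component of $\tilde\Gamma$ is one of the $N_i\cap S'$ and dominates $\Lambda$, a contradiction. Finally, an elliptic curve cannot dominate $\Lambda$, so there are no simple elliptic points.

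\smallskip
{\em Step 2. The surface $F$ is elliptic over $C$.}
We have $K_F=L|_F-C$ and $H^0(K_F)=H^0(K_S)$. Since $N_1$ has coefficient one in $\Phi$, the curve $C$ is not fixed in $|K_F|$. The Albanese fibration $f\colon F\to\Lambda\simeq C$ contracts the mobile part, and it contracts the fixed curves by Lemma \ref{lem:mon}. So $f$ is elliptic. As in Step 6 above, the minimal resolution of $F$ has no $(-1)$-curves. The canonical bundle formula gives
\begin{equation}\label{eq:KF}
K_F\simeq f^*(K_C+\lambda),\qquad\lambda=\mathcal N^*_{C/F},\qquad\deg\lambda\geq0.
\end{equation}

\smallskip
{\em Step 3. The surface $B$ is smooth.}
Let $\hat X\to X$ be the blow-up of $B$, with exceptional divisor $E$. Set $M=L-E$, and regard $H^0(X,L)$ as a space of sections of $M$. Near a point of $C$ there are coordinates with
$$\mathcal I_S=(u_1,\dots,u_{n-3},xy),\qquad\mathcal I_B=(u_1,\dots,u_{n-3},x),$$
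and at the other points of $B$ we have $\mathcal I_S=\mathcal I_B$. So $V$ cuts out a copy of $F$ in $\hat X$. It meets $E$ transversally along $C$, and $M|_F=K_F$. Thus the base locus of our sections of $M$ is that of $|K_F|$, which consists of finitely many fibres of $f$. In particular $M$ is nef.

Let $\hat Y\subset\hat X$ be the zero scheme of $V'$, and let $\hat B=E\cap\hat Y$. Over $X\setminus C$ the pair $(\hat Y,\hat B)$ is isomorphic to $(Y,B)$, and $Y$ is smooth there by (G). Over a neighbourhood of $C$, both $\hat Y$ and $\hat B$ are smooth: along $F$ by transversality, and elsewhere by Bertini's theorem. The non-trivial fibres of $\hat Y\to Y$ are lines over the singular points of $Y$. So $\hat Y$ is a smooth Calabi--Yau threefold.

By \eqref{eq:KF} and log abundance \cite{KMM94}, a multiple of $M$ defines an elliptic fibration of $\hat Y$. The divisor $\hat B=L-M$ has degree one on the general fibre. It is relatively ample, because $aL+M$ is ample for $a\gg0$. By \cite[Lemma 2.13]{HS25b}, such a fibration factors through an equidimensional fibration $\hat Y\to U'$ with integral fibres. As in Step 1 of the proof of \cite[Prop.3.2]{HS25b}, the surface $U'$ is smooth and the fibration is flat. So all its fibres have arithmetic genus one.

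The surface $\hat B$ has rational singularities, so $\sO_{\hat B}$ has no higher direct image under the birational map $\hat B\to U'$. Hence $\hat B$ contains no fibre, and $\hat B\simeq U'$. It follows that $B$ is smooth, and that $\hat B$ is its blow-up at the $\ell$ singular points of $Y$. If $\ell=0$ we are done.

\smallskip
{\em Step 4. If $\ell>0$, the base scheme is $B$.}
The normal bundle of $\hat B$ in $\hat Y$ is $K_{\hat B}$. So $\hat Y$ has a Weierstra\ss\ equation $y^2=x^3+a_4x+a_6$ with $a_i\in H^0(\hat B,-iK_{\hat B})$, cf.\ \cite[Prop.2.11]{HS25b}.

We claim that $-K_{\hat B}$ is nef. If $K_{\hat B}\cdot\Gamma>0$ for a curve $\Gamma$, then $a_4$ and $a_6$ vanish on $\Gamma$. Since $\hat Y$ is smooth, the divisor of $a_6$ is smooth along $\Gamma$. Thus $\Gamma^2=-6K_{\hat B}\cdot\Gamma$, and adjunction gives $2g(\Gamma)-2\leq-5$. This proves the claim.

Hence $-K_B$ is nef with $K_B^2\geq\ell>0$. As $C\simeq L-K_{\hat B}$ on $\hat B$, we obtain
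$$\deg\lambda=-K_{\hat B}\cdot C=K_{\hat B}^2-K_B\cdot L\geq1.$$

Suppose that equality holds. By the Hodge index theorem, $B$ is a del Pezzo surface of degree one, $L|_B=-K_B$ and $\ell=1$. Let $x$ be the singular point of $Y$, and let $\beta$ be the Bertini involution of $B$. The system $|-2K_B|$ is pulled back from $B/\beta$, so $|M|_{\hat B}|$ has a base point over $\beta(x)$. (If $\beta(x)=x$, note that the invariant linear forms on $T_xB$ span at most a line.) But the base locus of $M$ meets $E$ in a finite set, which is independent of $V'$. So $x$ lies in a finite set independent of $V'$, and this contradicts (G).

Thus $\deg\lambda\geq2$, and $|K_F|$ is basepoint-free. So the sections of $L$ generate $M$. They therefore generate $\mathcal N^*_{B/X}\otimes L$ and have no common zero outside $B$. By Nakayama's lemma the base scheme is $B$.
\end{proof}

\subsection{The case $\dim U=1$}

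Here $M'\simeq kF'$ with $k=h^0(Y,L)-1\geq2$. Let $T\subset\PP^{k+n-3}$ be the image of $X$ under the map given by $|L|$. Its general linear section of codimension $n-3$ is the image of $Y$, a rational normal curve of degree $k$. So $T$ has dimension $n-2$ and minimal degree. By \cite{EH87} it is a quadric, a rational normal scroll, or a cone over the Veronese surface (possibly with empty vertex).

\begin{proposition}\label{prop:one}
If $n=4$ and $\dim U=1$, then $X$ is a product of two del Pezzo surfaces of degree one.
\end{proposition}

\begin{proof}
{\em Step 1. With $R=N\cap F'$, we have $h^0(K_{F'})=h^0(K_{F'}+R)=1$ and $h^0(F,L)=1$.}
By \cite[Thm.6.3]{Fuj11b} we have $H^1(\PP^1,\varphi_*\omega_{Y'}(N)\otimes\sO(1))=0$. So $\varphi_*\omega_{Y'}(N)\otimes\sO(k)$ is globally generated. By \eqref{eq:adj} its sections are those of $L|_Y$, which span a subsheaf of rank one. Hence $h^0(K_{F'}+R)=1$. The other equalities follow because $K_{Y'}$, $N-\Delta$ and $L|_F$ are effective.

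\smallskip
{\em Step 2. Suppose that $T$ is a scroll, and let $\mathfrak a$ be the pencil without fixed components on $X$ induced by a ruling. Then $\Bs\mathfrak a$ contains a component of $B$.}

Otherwise a general $A\in\mathfrak a$ cuts out $F$ on $Y$. If $\mathfrak a$ is basepoint-free, then $A$ is a smooth Fano threefold and $F$ is a K3 surface. So $h^0(F,L)\geq3$, which contradicts Step 1.

Thus $\Bs\mathfrak a$ is a surface, and its intersection with $Y$ contains a curve $\Gamma$. This curve lies on all the mobile components of $S$. It is therefore a double curve of $S$, and it gives a component $\Gamma'$ of $R$ birational to $\Gamma$.

By Step 1 and Serre duality, $H^1(\sO_{F'})\to H^1(\sO_R)$ is surjective. So $\Pic^0(R)$ is a quotient of the abelian variety $\Pic^0(F')$, which has dimension at most two because $p_g(F')=1$. Hence the dual graph of $R$ is a forest with at most two irrational vertices. The same surjectivity and Lemma \ref{lem:mon} show that $\Gamma'$ is rational.

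For a component $R_i$ of valency $d_i$, formula \eqref{eq:adj} gives
$$0\leq L\cdot R_i\leq2g(R_i)-2+d_i.$$
So every leaf is irrational. As $L\cdot\Gamma'>0$, the vertex $\Gamma'$ has valency at least three. Its tree then has at least three leaves, a contradiction.

\smallskip
{\em Step 3. We have $T\simeq\PP^1\times\PP^1\subset\PP^3$.}
By Lemma \ref{lem:lc}, no member of $|L|$ has multiplicity at least two along a component of $B$. This excludes the Veronese surface, for which $|L|$ contains twice a divisor. A scroll of degree at least two other than the smooth quadric has a hyperplane section containing two general rulings. So it is excluded by Step 2.

\smallskip
{\em Step 4. Conclusion.}
We have $L\simeq A_1+A_2$, where $A_i$ is a general member of a pencil whose base scheme $B_i$ is a non-empty surface. By the multiplicity bound in Step 3, no component of $B_i$ lies in a member of the other pencil. So we may take $F=A_1\cap A_2$, and $\omega_F\simeq\sO_F$. Since $p_g(F')=1$, the surface $F$ is normal with Du Val singularities. From $h^0(F,L)=1$ we see that $F$ is abelian and $L^2\cdot F=2$.

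The classes $\Theta_i=A_i|_F$ are effective and non-zero, and their sum is $L|_F$. Thus $L\cdot\Theta_i=1$. The Hodge index theorem gives $\Theta_i^2=0$, so $A_1^2\cdot A_2^2=\Theta_1\cdot\Theta_2=1$.

Every component of $B_1$ contributes positively to $L\cdot A_2\cdot B_1=1$, so $B_1$ is integral. As $A_2^2\cdot B_1=1$, the Hodge index theorem gives $L|_{B_1}\equiv A_2|_{B_1}$. Hence $A_1$ is numerically trivial on the base locus of its pencil. So $A_1$ is nef of numerical dimension two, and the same holds for $A_2$.

By the basepoint-free theorem, $A_i$ is the pull-back of an ample Cartier divisor under a fibration $X\to\Sigma_i$ onto a normal surface. The map $X\to\Sigma_1\times\Sigma_2$ is finite since $L$ is ample. It has degree one since $A_1^2\cdot A_2^2=1$. So it is an isomorphism, and the $\Sigma_i$ are smooth del Pezzo surfaces of degree one.
\end{proof}

\section{Proof of the remaining theorems}

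\begin{proof}[Proof of Theorem \ref{thm:list}]
Assume that the general anticanonical divisor is singular. By Theorem \ref{thm:main} the base locus contains a surface. By Propositions \ref{prop:two} and \ref{prop:one}, either $X$ is a product as stated, or the base scheme is a smooth irreducible surface $B$. The latter fourfolds are exactly those classified in \cite[Thm.1.2, Cor.1.3]{HS25b}. The converse is \cite[Thm.1.3]{HS25a} and \cite[Ex.2.12]{HV11}.

It remains to prove that $|2L|$ is basepoint-free, where $L=-K_X$. This follows from Theorem \ref{thm:ladder} if there is no base surface, and it is clear for the products. So we may assume that we are in the situation of Proposition \ref{prop:two}.

We first show that $\deg\lambda\geq1$ and that $|2K_S|$ is basepoint-free, whether or not $Y$ is singular. The proof that $-K_{\hat B}$ is nef did not use $\ell>0$. We have $p_g(B)=0$ and $H_1(B)=0$, so $K_{\hat B}$ is not numerically trivial. Thus $B$ is rational, and $\deg\lambda=-K_{\hat B}\cdot C\geq1$ because $C$ is nef and big on $\hat B$.

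On the elliptic surface $F$ we have $2L|_F=2C+f^*(2K_C+2\lambda)$. All fibres are integral, since they have degree one for $L$. So $\sO_F(2C)$ is relatively generated, with direct image $\sO_C\oplus\lambda^{-2}$. It follows that $2L|_F$ is globally generated and that its sections surject onto $H^0(C,2K_C)$.

On $B$ we have $2L|_B-C=K_B+L|_B$, so the sections of $2L|_B$ also surject onto $H^0(C,2K_C)$. Moreover $-K_B$ is effective by Riemann--Roch, and $-K_B\cdot2L\geq2$. On a rational surface with effective anticanonical class, a nef divisor of anticanonical degree at least two is basepoint-free \cite[Thm.III.1]{Har97}. So $2L|_B$ is globally generated.

Gluing sections along $C$, we see that $|2K_S|$ is basepoint-free. All its sections extend to $X$, so $|2L|$ is basepoint-free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
If $L$ does not generate $\Pic X$, then $|L|$ is basepoint-free. So we may assume that every member of $|L|$ is a prime divisor. Suppose that the base locus contains a surface.

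{\em 1st case: $\dim U=2$.} If $Y$ is smooth, then $\rho(Y)=1$ by the Lefschetz theorem, which contradicts Proposition \ref{prop:two}. So the base scheme is a smooth surface $B$. The bundle $\mathcal N^*_{B/X}\otimes L$ is globally generated of rank $n-2$, so $n-4$ general sections are independent at every point of $B$. They cut out a smooth Fano fourfold of Picard number one, with at least four anticanonical sections and with base scheme $B$. By \cite[Thm.1.5]{HS25b} such a fourfold has a fibration onto a surface, a contradiction.

{\em 2nd case: $\dim U=1$.} At a general point of $B$, the sections in $V$ generate $\mathcal I_B$. So the fibre of the blow-up of $B$ over this point embeds as a linear $\PP^{n-3}$ in $T$. If $T$ is a quadric, its rank is therefore at most four. Scrolls and Veronese cones also lie on quadrics of rank three or four. Hence there is a relation $s_1s_2=s_3s_4$ between non-zero sections of $L$, with $s_1,s_3,s_4$ linearly independent. This is impossible, since their divisors are prime.
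\end{proof}

\end{document}
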